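# Soliton resolution for generic inhomogeneous nonlinear Schrödinger equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $i\partial_tu+\Delta u+f(x,|u|^2)u=0$ on $\mathbb R^d$, $d\le 3$, where $f$ is real, smooth, energy-subcritical and short range in $x$. For generic $f$, we prove that every solution bounded in $H^1$ converges in $\dot H^1$ to the sum of a free wave and a single solitary wave. The solution may be arbitrarily large, and no symmetry or spectral assumption is made. The conclusion also holds almost surely after an arbitrarily small random perturbation of any $f$ with compact spatial support. It is false for some $f$. The main step is a Liouville theorem for non-radiative solutions, proved by a counting argument.

## 1. Introduction

We study the inhomogeneous nonlinear Schrödinger equation

$$
i\partial_tu+\Delta u+f(x,|u|^2)u=0,\qquad x\in\mathbb R^d. \tag{1.1}
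$$

For $f(x,s)=|x|^{-1}s$ and $d=3$, Guzmán and Murphy [GM] proved scattering below the ground state without symmetry. Their key observation is that the decay of the coefficient makes anything far from the origin evolve linearly.

The question behind such threshold theorems is what happens above the threshold. For a decaying nonlinearity, the soliton resolution conjecture predicts that every bounded solution splits into one nonlinear bound state and radiation. We prove this for generic smooth subcritical $f$.

### 1.1. The result

Fix $d\in\{1,2,3\}$, $\sigma>1$ and $2\le p<\infty$, with $p<4$ if $d=3$. For real $f\in C^\infty(\mathbb R^d\times[0,\infty))$ put

$$
[f]_k=\max_{|\alpha|+j\le k}\ \sup_{x,s}\ \langle x\rangle^{\sigma}(1+s)^{j-p/2}\,|\partial_x^\alpha\partial_s^jf(x,s)|.
$$

The functions with all $[f]_k$ finite form a Fréchet space. For an open ball $B$, let $\mathcal X_B$ be the closed subspace of functions vanishing for $x\notin B$. Let $\mathcal X$ be the closure of $\bigcup_B\mathcal X_B$. For example, $\mathcal X$ contains $V(x)\pm\langle x\rangle^{-b}s$ for every real Schwartz potential $V$ and every $b>\sigma$.

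The conserved mass and energy are

$$
M(u)=\int|u|^2,\qquad E_f(u)=\int|\nabla u|^2-G_f(x,|u|^2),\qquad G_f(x,s)=\int_0^sf(x,s')\,ds'.
$$

A *bound state* of frequency $\omega\in\mathbb R$ is a complex-valued $Q\in H^1$, possibly zero, with

$$
-\Delta Q+\omega Q=f(x,|Q|^2)Q.
$$

A *bounded solution* on an interval $I$ is a solution in $C(I;H^1)\cap L^\infty(I;H^1)$. A bounded solution on $\mathbb R$ is *non-radiative* if $e^{-it\Delta}u(t)\rightharpoonup0$ both as $t\to+\infty$ and as $t\to-\infty$. Every bounded solution with precompact orbit in $L^2$ is non-radiative. This includes breathers and quasi-periodic solutions.

**Definition.** We call $f\in\mathcal X$ *resolving* if both of the following hold.

**(I)** Every non-radiative solution of (1.1) is a solitary wave $e^{i\omega t}Q$.

**(II)** For every bounded solution $u$ on $[0,\infty)$ there are $u_+\in H^1$, a bound state $Q$ of frequency $\omega\ge0$, and a real $C^1$ function $\gamma$ with $\gamma'(t)\to\omega$, such that

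$$
\lim_{t\to\infty}\big\|u(t)-e^{i\gamma(t)}Q-e^{it\Delta}u_+\big\|_{\dot H^1}=0,
\qquad E_f(u)=E_f(Q)+\|\nabla u_+\|_2^2. \tag{1.2}
$$

By time reversal, (II) then also holds as $t\to-\infty$. The error in (1.2) is bounded in $L^2$, so it also tends to zero in $L^r$ for $2<r\le6$.

**Theorem 1.1.**

**(a)** *The resolving nonlinearities contain a dense $G_\delta$ subset of $\mathcal X$. The same holds in each $\mathcal X_B$, and in the subspace $\{f\in\mathcal X:f(\cdot,0)=0\}$.*

**(b)** *For each ball $B$ there is a random real Schwartz function $g(x,s)$, supported in $\overline B\times[0,\infty)$, such that for every $f\in\mathcal X_B$ the nonlinearity $f+g$ is almost surely resolving. One can require $g$ to lie in any prescribed neighbourhood of zero in Schwartz space.*

Only the equation is generic. Once it is chosen, the conclusion holds for all bounded solutions, including those that converge to excited or unstable states.

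If $G_f\le C(s+s^{1+p_0/2})$ with $0\le p_0<4/d$, the conservation laws and the Gagliardo–Nirenberg inequality make every $H^1$ solution global and bounded. This gives, for example, the following.

**Corollary 1.2.** *The resolution (1.2) holds for all initial data in $H^1$ in each of these cases:*

1. *$d=1$, $p<4$, and $f$ lies in a dense $G_\delta$ subset of $\mathcal X$.*
2. *Almost surely, for $i\partial_tu+\Delta u+Vu-a|u|^2u+g(x,|u|^2)u=0$ with $d\le3$. Here $V,a\in C_c^\infty(B)$ are arbitrary real functions with $a\ge0$, and $g$ is as in Theorem 1.1(b).*

**Genericity cannot be dropped.** Choose $V\in C_c^\infty$ such that $-\Delta-V$ has a positive ground state $\varphi_0$ and another eigenfunction $\varphi_1$, with eigenvalues $-\omega_0\neq-\omega_1$. For small $\epsilon>0$, the function

$$
u=e^{i\omega_0t}\varphi_0+\epsilon e^{i\omega_1t}\varphi_1
$$

satisfies $|u|^2\ge s_1>0$ on $\operatorname{supp}V$. It therefore solves (1.1) with $f=V(x)\eta(s)$, where $\eta$ is smooth, vanishes near $0$, and equals $1$ on $[s_1,\infty)$. It violates both (I) and (II).

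**Scope.** The theorem does not decide whether a particular $f$ is resolving. It does not cover translation-invariant nonlinearities or the singular scale-invariant equation of [GM]. We do not claim convergence in $L^2$, since we do not exclude mass escaping at zero velocity.

### 1.2. Previous results

*Below and near the ground state.* The method of Kenig and Merle [KM] gives sharp scattering thresholds. See [MMZ, GM] for non-radial inhomogeneous equations, [LYZ] for their dynamics at the threshold, and Su and Zhao [SZ] for the non-radial quintic equation in $\mathbb R^3$. Nakanishi and Schlag [NS] treat radial cubic NLS slightly above the ground state energy.

*Small data.* With a trapping potential, convergence to one bound state is known under spectral and Fermi golden rule hypotheses [SW, TY, CM]. Sigal [Si] used the golden rule to show that periodic and quasi-periodic solutions are unstable under generic perturbations.

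*Large data.* Tao [T1, T2] proved convergence, modulo radiation and symmetries, to a compact attractor in high dimensions. Liu and Soffer [LS] and Soffer and Wu [SWu] obtained decompositions into a free wave and a localized or weakly localized part. Hassell, Jia and Wu [HJW] prove conditional scattering in spacetime cones and survey the current situation. These results do not identify the non-scattering part. The missing step is a Liouville theorem such as (I); see [So] and [T2, §2].

*Special structure.* Resolution is known for integrable equations, for example [BJM], and for the equivariant self-dual Chern–Simons–Schrödinger equation [KKO]. Attraction to the set of solitary waves is known for Klein–Gordon fields with a point nonlinearity [KK]. Komech [Ko] conjectured that attraction to solitary waves holds for generic $U(1)$-invariant equations.

Theorem 1.1 proves a form of this conjecture for (1.1). To my knowledge, it is the first soliton resolution theorem for solutions of unrestricted size, in the presence of solitons, for non-integrable Schrödinger equations with a smooth local nonlinearity.

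### 1.3. The idea

Suppose that $f$ is supported in a ball and that $u$ is non-radiative. Inside the ball, $u$ is determined by $f$ and by the wave $h$ arriving from its past. The function $h$ is smooth, with bounds that do not involve high derivatives of $f$. Hence, to any precision $N^{-A}$, there are at most $e^{\sqrt N}$ possibilities for $h$ on the time interval that matters.

If $|u|^2$ varies in time, it sweeps across an interval of the variable $s$. We write $cN$ random bits into $f$ along this interval. The solution converts them into a source of high temporal frequency, which radiates. We show that two substantially different bit strings cannot both give zero radiation with nearly the same $h$. Since $e^{\sqrt N}\ll e^{c'N}$, almost all bit strings are excluded.

Counting by metric entropy goes back to Kolmogorov and Vitushkin; see [KT]. The notion of "almost every" in (b) is prevalence [Ch, HSY].

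Section 2 reduces the problem to non-radiative solutions. It follows the incoming/outgoing method of Enss [E] and the strategy of [T1]. Section 3 contains the counting argument, and Section 4 completes the Liouville theorem. Sections 5 and 6 rule out drifting along a continuum of bound states.

## 2. Reduction to non-radiative solutions

Write $F_f(u)=f(x,|u|^2)u$ and $\langle u,v\rangle=\int u\bar v$. Along a solution we abbreviate $F(t)=F_f(u(t))$. Let $\mathcal D$ be the set of $\phi$ with $\hat\phi\in C_c^\infty(\mathbb R^d\setminus\{0\})$. It is dense in $L^2$.

### 2.1. Standard facts

**Local theory** [Ka; Ca, Ch. 4]. Equation (1.1) is locally well-posed in $H^1$ and conserves $M$ and $E_f$. Distributional solutions in $L_t^\infty H^1$ are unique and continuous in $H^1$. On unit intervals $I$, a bounded solution obeys the admissible Strichartz bounds in $L^a(I;W^{1,r})$, with constants depending only on its $H^1$ bound and on $[f]_1$.

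Fix $m>1$, with $mp<4$ if $d=3$. Sobolev embedding then gives

$$
\sup_{|I|=1}\|u\|_{L^{mp}(I;L^\infty)}<\infty. \tag{2.1}
$$

**Weak limits.** Suppose $f_j\to f$ in $\mathcal X$ and $u_j\rightharpoonup u$ in $H^1$. By Rellich's theorem and the decay in $x$,

$$
F_{f_j}(u_j)\to F_f(u)\ \text{ in }H^{-1},\qquad \int G_{f_j}(x,|u_j|^2)\to\int G_f(x,|u|^2). \tag{2.2}
$$

Consequently, uniformly bounded solutions for $f_j$, on intervals exhausting $\mathbb R$, have a subsequence converging weakly at every time to a bounded solution for $f$.

**Composition.** For an integer $k\ge2$ and $0<\nu<k$,

$$
\|\langle x\rangle^\sigma F_f(u)\|_{H^\nu}\lesssim [f]_{k+1}(1+\|u\|_\infty)^{\max(p,k)}\|u\|_{H^\nu}. \tag{2.3}
$$

Indeed, telescoping over Littlewood–Paley partial sums gives $\langle x\rangle^\sigma F_f(u)=\sum_{j\ge0}m_j\Delta_ju$. The real-linear coefficients $m_j$ satisfy

$$
\|\partial^\alpha m_j\|_\infty\lesssim2^{j|\alpha|}[f]_{k+1}(1+\|u\|_\infty)^{\max(p,k)},\qquad|\alpha|\le k,
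$$

and Meyer's multiplier lemma applies [AG, Ch. II].

By (2.1) and (2.3), a bounded solution has $\langle x\rangle^\sigma F$ bounded in $L^m(I;H^1)$, uniformly over unit intervals. For $\phi\in\mathcal D$, non-stationary phase gives $\|\langle x\rangle^{-\sigma}e^{it\Delta}\phi\|_2\lesssim_\phi\langle t\rangle^{-\sigma}$. Therefore

$$
\frac{d}{dt}\langle u(t),e^{it\Delta}\phi\rangle=i\langle F(t),e^{it\Delta}\phi\rangle,
\qquad
\int_{|t|\ge T}|\langle F(t),e^{it\Delta}\phi\rangle|\,dt\le C\langle T\rangle^{1-\sigma}. \tag{2.4}
$$

The integral is restricted to the interval on which $u$ is a bounded solution. The constant depends only on $\phi$, $[f]_3$ and the $H^1$ bound.

**Spectral theory** [RS]. Let $V$ be real, smooth and $O(\langle x\rangle^{-\sigma})$. Then $-\Delta-V$ has essential spectrum $[0,\infty)$ and, by Kato's theorem, no positive eigenvalues. By unique continuation, a nonzero eigenfunction cannot vanish on a nonempty open set. The same is then true of a product of two nonzero eigenfunctions.

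### 2.2. Compactness and regularity

Let $P_K$, $K\in2^{\mathbb Z}$, be the Littlewood–Paley projections. Split $P_K=\sum_eP_{K,e}$ over a fixed finite set of unit vectors. Here $P_{K,e}$ has a smooth symbol $\pi_e(\xi/K)$, supported where $|\xi|\le2K$ and $\xi\cdot e\ge K/4$. Let $\mathbf 1_e^\pm$ be the indicator function of $\{\pm x\cdot e>0\}$.

**Lemma 2.1.** *For $r\ge0$ and $K\ge K_0>0$,*

$$
\|\mathbf 1_e^\pm e^{\mp ir\Delta}P_{K,e}\langle x\rangle^{-\sigma}\|_{L^2\to L^2}\lesssim_{K_0}\langle Kr\rangle^{-\sigma}.
$$

*Proof.* Take the upper sign; the other case is symmetric. For inputs supported in $|y|\ge Kr/4$, the weight gives the bound.

For $|y|<Kr/4$ and $x\cdot e>0$, the phase $(x-y)\cdot\xi+r|\xi|^2$ has derivative at least $Kr/4$ in the direction $e$. Its gradient thus has size $\gtrsim Kr+|x-y|$. The kernel is therefore $O_L\big(K^d(1+K^2r+K|x-y|)^{-L}\big)$ for every $L$, and Schur's test finishes the proof. ∎

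**Proposition 2.2.** *Let $f\in\mathcal X$.*

1. *If $u$ is a bounded solution on $[0,\infty)$, then $e^{-it\Delta}u(t)$ has a weak limit $u_+\in H^1$. With $v(t)=u(t)-e^{it\Delta}u_+$, the set $\{\nabla v(t):t\ge0\}$ is precompact in $L^2$.*
2. *Every weak limit point of this $u(t)$ as $t\to\infty$ is the initial value of a non-radiative solution.*
3. *Every non-radiative solution lies in $L^\infty(\mathbb R;H^\nu)$ for all $\nu$. It is smooth, and all its spacetime derivatives are bounded.*

*Proof.* (1) The weak limit exists by (2.4). Duhamel's formula, from $+\infty$ and from $0$, gives

$$
\begin{aligned}
\mathbf 1_e^+P_{K,e}v(t)&=-i\int_0^\infty\mathbf 1_e^+e^{-ir\Delta}P_{K,e}F(t+r)\,dr,\\
\mathbf 1_e^-P_{K,e}v(t)&=\mathbf 1_e^-e^{it\Delta}P_{K,e}(u(0)-u_+)+i\int_0^t\mathbf 1_e^-e^{ir\Delta}P_{K,e}F(t-r)\,dr.
\end{aligned} \tag{2.5}
$$

Fix $K$. By Lemma 2.1, the parts of the integrals with $r>R$ tend to zero in $L^2$ as $R\to\infty$, uniformly in $t$. The parts with $r\le R$ lie in a fixed multiple of the closed convex hull of

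$$
\{\mathbf 1_e^\pm e^{ir\Delta}P_{K,e}\langle x\rangle^{-\sigma}\Phi:\ |r|\le R,\ \|\Phi\|_2\le1\}.
$$

This hull is compact, because $P_{K,e}\langle x\rangle^{-\sigma}$ is a compact operator. The free term in (2.5) is continuous in $t$, and tends to zero by Lemma 2.1 and density. Thus $\{P_Kv(t)\}$ is precompact in $L^2$.

Let $\tilde P_K$ be a fattened projection. For $K\ge1$ and $\nu\ge0$ we have

$$
\|\langle x\rangle^\sigma\tilde P_KF\|_2\lesssim K^{-\nu}\|\langle x\rangle^\sigma F\|_{H^\nu}.
$$

This follows from Young's inequality for even integers $\nu$, and in general by interpolation. Put $\epsilon_0=1-1/m$. Lemma 2.1 and Hölder's inequality on unit intervals bound the integrals in (2.5) by

$$
CK^{-\nu-\epsilon_0}\sup_{|I|=1}\|\langle x\rangle^\sigma F\|_{L^m(I;H^\nu)}. \tag{2.6}
$$

Taking $\nu=1$, and using $u(0)-u_+\in H^1$, we obtain $\sup_t\|\nabla P_{>K}v(t)\|_2\to0$ as $K\to\infty$. For small $K$ we have $\|\nabla P_{\le K}v(t)\|_2\lesssim K$. This proves (1).

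(2) Let $t_j\to\infty$. Pass to a subsequence with $u(t_j+t)\rightharpoonup U(t)$ for all $t$. Apply (2.4) to $u(t_j+\cdot)$. Up to an error $O(\langle t\rangle^{1-\sigma})$, the quantity $\langle u(t_j+t),e^{it\Delta}\phi\rangle$ equals $\langle e^{it_j\Delta}u_+,\phi\rangle$ if $t>0$, and $\langle e^{it_j\Delta}u(0),\phi\rangle$ if $-t_j<t<0$. Both tend to zero as $j\to\infty$. Hence $|\langle U(t),e^{it\Delta}\phi\rangle|\lesssim\langle t\rangle^{1-\sigma}$, so $U$ is non-radiative.

(3) For a non-radiative solution, (2.5) holds for all $t\in\mathbb R$ with $v=u$, with no free term, and with both integrals taken over $(0,\infty)$.

Suppose $u\in L^\infty H^\nu$ with $1\le\nu<2$. Then (2.1), (2.3) with $k=2$, and (2.6) give $u\in L^\infty H^{\nu+\epsilon_0/2}$. After finitely many steps the exponent exceeds $3/2$, so $u$ is bounded. We can then use (2.3) with any $k$, and the iteration continues indefinitely. The equation controls the time derivatives. ∎

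In particular, bound states lie in every $H^\nu$. By Kato's theorem, nonzero bound states have $\omega\ge0$.

## 3. The counting argument

Let $|g|_k=\max_{|\alpha|\le k}\sup\langle(x,s)\rangle^k|\partial^\alpha g|$ denote the Schwartz norms.

**Definition.** A closed set $\mathcal C\subset\mathcal X$ is *$B$-negligible* if the following holds for all $k\in\mathbb N$ and $\eta>0$. There is a random function $g$, taking values in a finite-dimensional subspace of $C_c^\infty(B\times(0,\infty);\mathbb R)$, such that $|g|_k\le\eta$ always and

$$
\mathbb P(f+g\in\mathcal C)\le\eta\qquad\text{for every }f\in\mathcal X_B.
$$

Let $Z\subset\mathbb R^d$ be compact and let $n\ge1$ be an integer. A *witness* for $f$ is a non-radiative solution $u$ such that

$$
\sup_t\|u(t)\|_{H^1}\le n,\qquad \max_{|\alpha|\le2}\|\partial_{t,x}^\alpha u\|_{L^\infty}\le n,\qquad
\big|\partial_t|u|^2(0,x_0)\big|\ge\frac1n\ \text{ for some }x_0\in Z. \tag{3.1}
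$$

Let $\mathcal B(Z,n)$ be the set of $f\in\mathcal X$ with $[f]_1\le n$ that have a witness.

**Proposition 3.1.** *The set $\mathcal B(Z,n)$ is closed. It is $B$-negligible for every ball $B\supset Z$.*

To prove closedness, let $f_j\to f$ have witnesses $u_j$. A subsequence converges, weakly in $H^1$ at each time and in $C^1_{\rm loc}(\mathbb R^{1+d})$, to a solution $u$ for $f$. By (2.4), $|\langle u_j(t),e^{it\Delta}\phi\rangle|\le C_\phi\langle t\rangle^{1-\sigma}$ uniformly in $j$. Thus $u$ is non-radiative, hence smooth, and (3.1) passes to the limit.

The rest of this section proves negligibility. Implicit constants depend only on $B,Z,n,d,\sigma,p$, unless indicated otherwise. We will fix a small $\kappa\in(0,1)$ and then a small $\delta\in(0,1)$, both depending only on these data. Given $k$ and $\eta$, put $A=2k+22$. Finally take $N$ large in terms of all the preceding parameters, and set

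$$
\varepsilon=N^{-A},\qquad J=\lfloor\kappa N\rfloor,\qquad T=\lceil N^{1/4}\rceil.
$$

### Step 1. There are few possible pasts

Let $u$ be a witness for an element of $\mathcal X_B\cap\mathcal B(Z,n)$. Then $|F|\lesssim\mathbf 1_B$.

Choose a probability density $\mu\in C_c^\infty(\delta/2,\delta)$, and put $\zeta(r)=\int_r^\infty\mu$. Averaging Duhamel's formula over the initial time gives

$$
u(t)=h(t)+i\int_0^\delta\zeta(r)e^{ir\Delta}F(t-r)\,dr,
\qquad h(t)=\int\mu(t-t')e^{i(t-t')\Delta}u(t')\,dt'. \tag{3.2}
$$

We claim that for every $L$,

$$
\|h\|_{C^L(\mathbb R\times B)}\le C_{L,\delta}, \tag{3.3}
$$

with a constant independent of the nonlinearity and of the witness.

For $P_{\le1}h$, this follows from the definition of $h$ and Bernstein's inequality. For $K>1$, non-radiation gives $P_Ku(t)=i\int_0^\infty e^{ir\Delta}P_KF(t-r)\,dr$ weakly. Hence

$$
P_Kh(t)=i\int\big(1-\zeta(t-t')\big)e^{i(t-t')\Delta}P_KF(t')\,dt'.
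$$

Only lags $r=t-t'\ge\delta/2$ occur. For such $r$ and for $x,x'\in B$, the kernel of $e^{ir\Delta}P_K$ and its $(r,x)$-derivatives of order at most $L$ are $O_{L,\delta}(K^{-1}\langle r\rangle^{-2})$. Indeed, when $Kr$ is large compared with the diameter of $B$, this is non-stationary phase. Otherwise $K\lesssim\delta^{-1}$ and $r\lesssim1$, and the bound is trivial. Differentiating the kernel and summing over $K$ proves (3.3).

Now cover the convex set $[-T,1]\times B$ by $O(TN^{1/5})$ balls of radius $N^{-1/20}$ with centres in the set. Take $L=20(A+5)$. At each centre, round the derivatives of $h$ of order less than $L$ to a grid of mesh $N^{-A-5}$. Call this list the *type* of $u$.

By (3.3), the number of types is at most

$$
\exp\big(C_{A,\delta}N^{9/20}\log N\big)\le e^{\sqrt N}. \tag{3.4}
$$

By Taylor's formula, two witnesses of the same type satisfy

$$
\|h_1-h_2\|_{L^\infty([-T,1]\times B)}\le C_{A,\delta}N^{-A-5}\le\varepsilon N^{-4}. \tag{3.5}
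$$

### Step 2. The random perturbation

For a witness put $\rho=|u|^2$. By (3.1), $|u(0,x_0)|\ge1/(2n^2)$. Therefore

$$
\big(x_0,\rho(0,x_0),\nabla\rho(0,x_0)\big)\in Z\times[(2n^2)^{-2},n^2]\times\{|\xi|\le4n^2\}.
$$

Let $\Xi$ be an $N^{-3}$-net in this compact set, with $|\Xi|\lesssim N^{21}$. We say that a witness *has cell* $c\in\Xi$ if this triple lies within $N^{-3}$ of $c$ for some $x_0$ as in (3.1).

Fix nonzero, nonnegative smooth functions $\chi$ on $\mathbb R^d$ and $\psi$ on $\mathbb R$. We take $\chi$ supported in the unit ball, and $\psi$ even and supported in $[-\frac1{20},\frac1{20}]$. Then $\hat\psi(\tau)=\int\psi(z)e^{iz\tau}dz$ is positive for $|\tau|\le5\pi$.

For $\theta\in\mathbb R^J$ and $c=(y,s_0,\xi)\in\Xi$, set

$$
b_\theta(z)=\sum_{j=1}^J\theta_j\psi(z-j),\qquad
g_{c,\theta}(x,s)=\chi\Big(\frac{N(x-y)}\kappa\Big)\,b_\theta\Big(N^2\big(s-s_0-\xi\cdot(x-y)\big)\Big).
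$$

Let $\theta^c$, $c\in\Xi$, be independent and uniformly distributed in $\{0,1\}^J$. Define

$$
g=\varepsilon\sum_{c\in\Xi}g_{c,\theta^c}.
$$

For large $N$, this function is supported in a fixed compact subset of $B\times(0,\infty)$, and $|g|_k\le C_{k,\kappa}\,\varepsilon N^{21+2k}\le\eta$.

**Claim.** *Let $f_1,f_2\in\mathcal X_B\cap\mathcal B(Z,n)$ have witnesses $u_1,u_2$ of the same type and the same cell $c$. Suppose that $f_1-f_2=\varepsilon g_{c,\vartheta}$ with $\vartheta\in\{-1,0,1\}^J$. Then $\sum_j\vartheta_j^2<J/4$.*

The claim implies the proposition. Fix $f\in\mathcal X_B$, a cell $c$, a type, and all $\theta^{c'}$ with $c'\ne c$. Consider the values of $\theta^c$ for which $f+g$ lies in $\mathcal B(Z,n)$ and has a witness of this cell and type. By the claim, they lie in one Hamming ball of radius $J/4$. By Hoeffding's inequality, that ball has probability at most $e^{-J/8}$. Summing over cells and types, we obtain

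$$
\mathbb P\big(f+g\in\mathcal B(Z,n)\big)\lesssim N^{21}e^{\sqrt N}e^{-J/8}.
$$

This tends to zero as $N\to\infty$, uniformly in $f$.

To prove the claim, suppose that $\sum_j\vartheta_j^2\ge J/4$. Write $c=(y,s_0,\xi)$, $w=u_1-u_2$, and

$$
F_{f_1}(u_1)-F_{f_2}(u_2)=S+\mathcal E,\qquad S=\varepsilon g_{c,\vartheta}(x,|u_1|^2)u_1,\qquad \mathcal E=F_{f_2}(u_1)-F_{f_2}(u_2).
$$

Then $|\mathcal E|\lesssim\mathbf 1_B|w|$. Both solutions are non-radiative, so (2.4) gives

$$
\iint(S+\mathcal E)\,\bar\phi\,dx\,dt=0\qquad\text{whenever }\phi(t)=e^{it\Delta}\phi_0,\ \phi_0\in\mathcal D. \tag{3.6}
$$

We will construct a free wave $\phi$ that violates (3.6).

### Step 3. The two solutions are close

Let $q=2d/(d-1)$, with $q=\infty$ if $d=1$. Then $\|e^{ir\Delta}\|_{L^{q'}\to L^q}\lesssim r^{-1/2}$ and $d/q'=(d+1)/2$. Put $W(t)=\|w(t)\|_{L^q(B)}$. We have

$$
\|S(t)\|_{q'}\lesssim\varepsilon N^{-(d+1)/2},\qquad \|\mathcal E(t)\|_{q'}+\|\mathcal E(t)\|_2\lesssim W(t)\lesssim1.
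$$

Subtract the two versions of (3.2) and use (3.5). For $t\in[-T,1]$, this gives

$$
W(t)\le C\varepsilon N^{-4}+C\delta^{1/2}\Big(\varepsilon N^{-(d+1)/2}+\sup_{[t-1,t]}W\Big).
$$

We require $C\delta^{1/2}\le1/2$ and iterate $T-1$ times. For large $N$,

$$
\sup_{|t|\le1}W(t)\lesssim\varepsilon N^{-4}+\delta^{1/2}\varepsilon N^{-(d+1)/2}+2^{-T}\lesssim\delta^{1/2}\varepsilon N^{-(d+1)/2}. \tag{3.7}
$$

### Step 4. A free wave that detects the bits

Let $x_0$ be the point associated with $u_1$ and $c$. Put $a=\partial_t|u_1|^2(0,x_0)$, so that $|a|\sim1$.

Let $\mathfrak j(|X|)$ be the average of $e^{iX\cdot e}$ over $e\in S^{d-1}$. For $d=1,2,3$, the function $\mathfrak j(z)$ is respectively $\cos z$, the Bessel function $J_0(z)$, and $\sin z/z$. It satisfies $\mathfrak j(0)=1$ and $|\mathfrak j^{(l)}(z)|\lesssim_l\langle z\rangle^{-(d-1)/2}$.

Fix a nonnegative $\beta\in C_c^\infty(\pi,5\pi)$ equal to $1$ on $[2\pi,4\pi]$. Define

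$$
\Theta(\tau)=\sum_{j=1}^J\vartheta_je^{ij\tau/a},\qquad
\phi(t,x)=\int\beta\Big(\frac\tau{|a|}\Big)\,\Theta(\tau)\,e^{-iN^2\tau t}\,\mathfrak j\big(N\sqrt\tau\,|x-y|\big)\,d\tau.
$$

This is a free Schrödinger wave with initial value in $\mathcal D$.

By Parseval's identity, $\Theta^{(l)}$ has $L^2$ norm $O_l(J^{l+1/2})$ on the range of integration. Put $R=N|x-y|$. Plancherel's theorem in $t$ gives

$$
\|t^l\phi(t,x)\|_{L_t^2}\lesssim_lN^{-2l-1}J^{1/2}(J+R)^l\langle R\rangle^{-(d-1)/2}. \tag{3.8}
$$

We use this in two ways. First, let $|x-y|\le\kappa/N$ and $t_*=J/N^2\le\kappa/N$. Then (3.8) says that $\|\langle t/t_*\rangle^l\phi\|_{L^2_t}\lesssim_lt_*^{1/2}$. By Cauchy–Schwarz,

$$
\int(\kappa^2+N^2t^2)\,|\phi(t,x)|\,dt\lesssim\kappa^2JN^{-2}. \tag{3.9}
$$

Second, on $B$ we have $J+R\lesssim N$, and $|x-y|^{-(d-1)}$ is integrable. Thus $\|\langle Nt\rangle^l\phi\|_{L^2(\mathbb R\times B)}\lesssim_lN^{-d/2}$ for every $l$. By Cauchy–Schwarz,

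$$
\int\langle Nt\rangle^l\|\phi(t)\|_{L^2(B)}\,dt\lesssim_lN^{-(d+1)/2}. \tag{3.10}
$$

### Step 5. The contradiction

Let $|x-y|\le\kappa/N$ and $N\ge\kappa^{-2}$. Taylor's formula at $(0,x_0)$, the bounds (3.1), and the definition of the cell give, for all $t\in\mathbb R$,

$$
\begin{aligned}
N^2\big(|u_1(t,x)|^2-s_0-\xi\cdot(x-y)\big)&=aN^2t+O(\kappa^2+N^2t^2),\\
u_1(t,x)&=u_1(0,x_0)+O(\kappa^2+N^2t^2).
\end{aligned}
$$

The function $b_\vartheta$ is bounded and Lipschitz, uniformly in $J$ and $\vartheta$. Hence

$$
S(t,x)=\varepsilon\,\chi\Big(\frac{N(x-y)}\kappa\Big)\Big[u_1(0,x_0)\,b_\vartheta(aN^2t)+O(\kappa^2+N^2t^2)\Big]. \tag{3.11}
$$

A direct computation gives

$$
\int b_\vartheta(aN^2t)\,\overline{\phi(t,x)}\,dt
=\frac1{|a|N^2}\int\beta\Big(\frac\tau{|a|}\Big)\hat\psi\Big(\frac\tau a\Big)\,\mathfrak j(\sqrt\tau R)\,|\Theta(\tau)|^2\,d\tau.
$$

Here $R\le\kappa$. For small $\kappa$ we therefore have $\mathfrak j(\sqrt\tau R)\ge1/2$, and the integrand is nonnegative. The interval $2\pi|a|\le\tau\le4\pi|a|$ is a full period of $\Theta$. So the right-hand side is

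$$
\gtrsim N^{-2}\sum_j\vartheta_j^2\gtrsim JN^{-2}.
$$

By (3.9), the error term in the bracket of (3.11) contributes $O(\kappa^2JN^{-2})$. Since $|u_1(0,x_0)|\gtrsim1$, we can fix $\kappa$ so small that the main term dominates. Integrating in $x$, we find $c_0>0$, independent of $\delta$, $A$ and $N$, with

$$
\Big|\iint S\bar\phi\Big|\ge c_0\,\varepsilon N^{-d-1}. \tag{3.12}
$$

To bound the contribution of $\mathcal E$, use (3.7) for $|t|\le1$ and $W\lesssim1$ for $|t|>1$. Applying (3.10) with $l=0$ and with $l=A+5$, we get

$$
\Big|\iint\mathcal E\bar\phi\Big|\le C\delta^{1/2}\varepsilon N^{-d-1}+C_A\,\varepsilon N^{-5}. \tag{3.13}
$$

Fix $\delta$ so that also $C\delta^{1/2}\le c_0/2$. For large $N$, (3.12) and (3.13) contradict (3.6). This proves the claim and Proposition 3.1. ∎

## 4. Stationary modulus implies a solitary wave

From now on, $D$ denotes either $\mathbb R^d$ or an open ball.

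**Proposition 4.1.** *Let $f\in\mathcal X$ vanish for $x\notin D$. If $u$ is non-radiative and $\partial_t|u|^2=0$ on $\mathbb R\times D$, then $u$ is a solitary wave.*

*Proof.* The potential $V=f(x,|u|^2)$ is smooth, independent of time, and $O(\langle x\rangle^{-\sigma})$. So $u(t)=e^{-itH}u(0)$ with $H=-\Delta-V$. Split $u=u_{\rm p}+u_{\rm c}$ into its pure point and continuous parts.

The eigenfunction expansion of $u_{\rm p}$ converges in the form domain $H^1$, uniformly in $t$. Its orbit is therefore precompact in $H^1$. By Proposition 2.2(1) with $u_+=0$, the set $\{\nabla u_{\rm c}(t):t\ge0\}$ is precompact in $L^2$.

The RAGE theorem gives $t_j\to\infty$ with $u_{\rm c}(t_j)\rightharpoonup0$. Then $\nabla u_{\rm c}(t_j)\to0$ in $L^2$ and $\int V|u_{\rm c}(t_j)|^2\to0$. So the conserved quantity $\langle Hu_{\rm c},u_{\rm c}\rangle$ is zero. The spectral measure of $u_{\rm c}$ is carried by $[0,\infty)$ and has no atom at $0$. Hence $u_{\rm c}=0$.

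Thus $u=\sum_{\omega\in\Sigma}e^{i\omega t}Q_\omega$ with nonzero eigenfunctions $Q_\omega$. The set $\Sigma\subset[0,\infty)$ is bounded and can accumulate only at $0$.

Suppose $\Sigma$ has at least two elements, and let $\omega_1>\omega_2$ be the two largest. If $\Sigma$ has a minimum, call it $\omega_*$. Otherwise choose $\omega_*\in\Sigma$ with $\omega_*<\omega_1-\omega_2$. In both cases, the positive number $\omega_1-\omega_*$ is a difference of two elements of $\Sigma$ in exactly one way.

The long-time average of $e^{-i(\omega_1-\omega_*)t}|u(t)|^2$, taken in $L^1(D)$, is therefore $Q_{\omega_1}\overline{Q_{\omega_*}}$. It is also zero, since $|u|^2$ is independent of time on $D$. This contradicts unique continuation. ∎

## 5. Families of bound states

Sections 2–4 show that, generically, every limit point of a bounded solution is a bound state. To obtain a single limit, we must exclude continua of bound states of equal energy. We identify bound states that differ by a constant phase, and use the metric $\inf_\gamma\|\nabla(Q_1-e^{i\gamma}Q_2)\|_2$.

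We need one observation about zero frequency. For a ball $B$, let

$$
Y_B=\{Q\in H^2(\mathbb R^d):\Delta Q=0\text{ a.e. outside }B\}.
$$

Then

$$
\Delta:Y_B\to L^2(B)\quad\text{is Fredholm.} \tag{5.1}
$$

Indeed, the map is injective. Its range consists of the $\Phi\in L^2(B)$ with $|\xi|^{-2}\hat\Phi\in L^2$. Since $\hat\Phi$ is analytic, this means that the finitely many moments of $\Phi$ of order at most $2-d/2$ vanish.

### 5.1. Bound states with the same modulus

**Lemma 5.1.** *Let $f\in\mathcal X$ vanish for $x\notin D$, and fix a function $\rho$ on $D$. Consider the nonzero bound states with $|Q|^2=\rho$ on $D$, modulo phase.*

1. *For each $\omega_0>0$, only finitely many of them have frequency $\omega\ge\omega_0$.*
2. *Those of frequency $0$ contain no connected set with more than one point.*

*Proof.* All these states are eigenfunctions of the same operator $H=-\Delta-f(x,\rho(x))$.

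Let $\mathcal V$ be a finite-dimensional eigenspace of $H$. It is closed under complex conjugation. Consider

$$
\mathcal T=\{Q\otimes\tilde Q\in\mathcal V\otimes\mathcal V:\ Q\tilde Q=\rho\text{ on }D\}.
$$

This is a complex affine algebraic set, being the intersection of the tensors of rank at most one with an affine subspace. By unique continuation and compactness of the unit sphere of $\mathcal V$, we have $\|Q\tilde Q\|_{L^1(D)}\gtrsim\|Q\|_2\|\tilde Q\|_2$. So $\mathcal T$ is bounded. A bounded complex affine algebraic set is finite.

The tensor $Q\otimes\bar Q$ determines $Q$ up to phase. Hence $\mathcal V$ contains only finitely many of our states. This proves (1), because the spectrum of $H$ in $(-\infty,-\omega_0]$ consists of finitely many eigenvalues of finite multiplicity. It also proves (2) when $D$ is a ball, because then $\ker H$ is finite-dimensional by (5.1).

It remains to prove (2) for $D=\mathbb R^d$. Let $O=\{\rho>0\}$. By elliptic estimates, convergence of our states implies locally uniform convergence, up to phase. The winding number of $Q$ along any loop in $O$ is thus constant on a connected family. Two members of such a family therefore satisfy $Q_2=e^{i\varphi}Q_1$ on $O$, with $\varphi$ smooth, real and single-valued.

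The currents $\operatorname{Im}(\bar Q_i\nabla Q_i)$ are divergence free, so $\nabla\cdot(\rho\nabla\varphi)=0$ on $O$. Let $\eta$ be smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Test the equation against $\eta(|Q_1|/\epsilon)\arctan\varphi$. This function has compact support in $O$, since $Q_1$ tends to zero at infinity. Using $|Q_1||\nabla\varphi|\le|\nabla Q_1|+|\nabla Q_2|$, we obtain

$$
\int_O\frac{\rho|\nabla\varphi|^2}{1+\varphi^2}\,\eta\Big(\frac{|Q_1|}\epsilon\Big)\lesssim\int_{\epsilon\le|Q_1|\le2\epsilon}\big(|\nabla Q_1|+|\nabla Q_2|\big)|\nabla Q_1|.
$$

The right-hand side tends to zero as $\epsilon\to0$. So $\varphi$ is locally constant. By unique continuation, $Q_2$ equals $Q_1$ up to a constant phase. ∎

### 5.2. Coincidences between bound states

A *relation* is a triple $\mathcal R=(\mathbf c,\mathbf m,\mathcal A)$ from the following countable list.

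- **(R1)** $\mathbf c=(1,-1)$, $\mathbf m\in\mathbb Q^2$, and $\mathcal A=(0,\infty)^2$.
- **(R2)** $\mathbf c=(1,-1)$, $\mathbf m=0$, and $\mathcal A=\{(\omega,\omega):\omega>0\}$.
- **(R3)** $\mathbf c=(\alpha_2-\alpha_3,\alpha_3-\alpha_1,\alpha_1-\alpha_2)$, $\mathbf m=0$, and $\mathcal A=\{(\alpha_1,\alpha_2,\alpha_3)\}$, where the $\alpha_i$ are distinct positive rationals.
- **(R4)** $\mathbf c=(1,-1)$, $\mathbf m=0$, and $\mathcal A=\{(0,0)\}$.

For $Q_i\in H^1$ and $\boldsymbol\omega\in\mathcal A$, set

$$
\Psi_f(\mathbf Q,\boldsymbol\omega)=\sum_ic_i\big[E_f(Q_i)+\omega_i(M(Q_i)-m_i)\big].
$$

A *coincidence* is a critical point of $\Psi_f$ with critical value zero. Explicitly, each $Q_i$ is a bound state of frequency $\omega_i$, and in addition:

- in (R1), $M(Q_i)=m_i$ and the two energies agree;
- in (R2), the two masses agree and the two energies agree;
- in (R3), $\sum_ic_i\big(E_f(Q_i)+\alpha_iM(Q_i)\big)=0$;
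- in (R4), the two energies agree.

For real $g\in C_c^\infty(\mathbb R^d\times(0,\infty))$, put

$$
\Gamma_g(\mathbf Q)=\sum_ic_i\int G_g(x,|Q_i|^2)\,dx.
$$

Then $\Psi_{f+\lambda g}=\Psi_f-\lambda\Gamma_g$. Let $\mathcal C(\mathcal R,g,n)$ be the set of $f\in\mathcal X$ that have a coincidence with $\|Q_i\|_{H^1}\le n$ and $|\Gamma_g(\mathbf Q)|\ge1/n$. In cases (R1)–(R3) we also require $\omega_i\in[1/n,n]$.

**Proposition 5.2.** *The set $\mathcal C(\mathcal R,g,n)$ is closed. It is $B$-negligible whenever $\operatorname{supp}g\subset B\times(0,\infty)$.*

*Proof.* Let $f_j\to f$ lie in the set. Along a subsequence, the frequencies converge and the bound states converge weakly. By (2.2), the limits are bound states for $f$. Every bound state satisfies

$$
\|\nabla Q\|_2^2+\omega M(Q)=\langle F_f(Q),Q\rangle. \tag{5.2}
$$

The right-hand sides converge by (2.2). So the gradients converge strongly, and in cases (R1)–(R3) the masses converge too. All the defining conditions therefore pass to the limit.

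Now fix $f\in\mathcal X_B$. We show that $\{\lambda\in\mathbb R:f+\lambda g\in\mathcal C(\mathcal R,g,n)\}$ has measure zero. Negligibility then follows by using $\lambda g$, with $\lambda$ uniform in a sufficiently small interval about zero.

Consider the map between real Banach spaces

$$
\mathcal N(\mathbf Q,\boldsymbol\omega,\lambda)=\big(\Delta Q_i-\omega_iQ_i+F_{f+\lambda g}(Q_i)\big)_i,\qquad\boldsymbol\omega\in\mathcal A.
$$

In cases (R1)–(R3), take $Q_i\in H^2$ and let the components take values in $L^2(\mathbb R^d)$. In case (R4), take $Q_i\in Y_B$ and values in $L^2(B)$. Every coincidence for $f+\lambda g$ is a zero of $\mathcal N$.

Since $H^2\subset C(\overline B)$, the maps $\mathcal N$, $\Psi_f$ and $\Gamma_g$ are $C^\infty$. The derivative of the nonlinear term is compact by Rellich's theorem. So $d\mathcal N$ is Fredholm, by (5.1) or by the invertibility of $\Delta-\omega$ for $\omega>0$.

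At a zero $z$, let $\Pi$ be a projection onto the range of $d\mathcal N(z)$. By the implicit function theorem, $\{\Pi\mathcal N=0\}$ is a smooth finite-dimensional manifold near $z$. By separability, countably many such manifolds $\mathcal M$ cover $\{\mathcal N=0\}$.

On $\mathcal M\cap\{\Gamma_g\ne0\}$, consider the smooth function $\Lambda=\Psi_f/\Gamma_g$. At a coincidence for $f+\lambda g$,

$$
\Lambda=\lambda,\qquad d\Lambda=\frac{d\Psi_f-\lambda\,d\Gamma_g}{\Gamma_g}=0.
$$

Thus $\lambda$ is a critical value of $\Lambda$ on one of these manifolds. By Sard's theorem, such values form a null set. ∎

## 6. Proof of Theorem 1.1

Choose compact sets $Z_l$ exhausting $D$. Choose also a countable family $\mathcal G$ of real functions in $C_c^\infty(D\times(0,\infty))$ that is dense in $L^2(D\times(0,\infty);\mathbb R)$. Let $\mathfrak E_D$ be the countable family consisting of all the sets $\mathcal B(Z_l,n)$ and all the sets $\mathcal C(\mathcal R,g,n)$ with $g\in\mathcal G$.

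**Proposition 6.1.** *Suppose that $f\in\mathcal X$ vanishes for $x\notin D$ and belongs to no member of $\mathfrak E_D$. Then $f$ is resolving.*

*Proof.* **Property (I).** Let $u$ be non-radiative. By Proposition 2.2(3), it has bounded derivatives. If $\partial_t|u|^2\ne0$ somewhere in $\mathbb R\times D$, then a time translate of $u$ shows that $f\in\mathcal B(Z_l,n)$ for large $l$ and $n$. This is excluded, so Proposition 4.1 gives (I).

**Coincidences.** Every coincidence for $f$ has $\Gamma_g=0$ for all $g\in\mathcal G$. This means that

$$
\sum_ic_i\mathbf 1_{\{s<|Q_i(x)|^2\}}=0\qquad\text{a.e. on }D\times(0,\infty).
$$

In each relation, no nonempty proper subfamily of the $c_i$ sums to zero. Therefore

$$
\text{in every coincidence, all the }|Q_i|\text{ agree on }D. \tag{6.1}
$$

**The limit set.** Let $u$ be a bounded solution on $[0,\infty)$, and take $u_+$ and $v$ from Proposition 2.2. Let $\Omega$ be the set of limit points of $v(t)$ as $t\to\infty$, in the norm $\|\nabla\cdot\|_2$. It is bounded in $H^1$. As the limit set of a continuous precompact curve, it is nonempty, compact and connected.

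If $v(t_j)\to Q$, then $u(t_j)\rightharpoonup Q$. By Proposition 2.2(2) and (I), $Q$ is a bound state. Moreover, (2.2) and the weak convergence $e^{it\Delta}u_+\rightharpoonup0$ give

$$
E_f(u)=E_f(Q)+\|\nabla u_+\|_2^2.
$$

So $E_f$ is constant on $\Omega$.

The frequency $\omega$ is continuous on $\Omega\setminus\{0\}$, as one sees by pairing the equation for $Q$ with a test function. By (5.2), $M$ is continuous where $\omega>0$.

Suppose that the image of $\Omega$ modulo phase has more than one point. In a compact connected metric space with more than one point, every point lies in arbitrarily small compact connected subsets with more than one point [Na, Ch. V]. We can therefore choose such a subset $\Omega'$, avoiding $0$, on which either $\omega\equiv0$ or $\omega\ge\omega_0>0$. There are four cases.

1. *$\omega\equiv0$.* Any two points of $\Omega'$ form a coincidence of type (R4). By (6.1), they have the same modulus on $D$. This contradicts Lemma 5.1(2).
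2. *$\omega\ge\omega_0$ and $M$ is not constant.* Then $M$ takes infinitely many rational values on $\Omega'$. Choose one point for each. Any two of these points form a coincidence of type (R1).
3. *$\omega\ge\omega_0$, $M$ is constant and $\omega$ is not.* Choose one point for each of the infinitely many rational values of $\omega$. Any three form a coincidence of type (R3), because $\sum c_i=\sum c_i\alpha_i=0$.
4. *$\omega\ge\omega_0$, and both $M$ and $\omega$ are constant.* Any two points of the infinite set $\Omega'$ form a coincidence of type (R2).

In cases 2–4, (6.1) gives infinitely many bound states, distinct modulo phase, with frequency at least $\omega_0$ and the same modulus on $D$. This contradicts Lemma 5.1(1).

Hence $\Omega\subset\{e^{i\alpha}Q:\alpha\in\mathbb R\}$ for a single bound state $Q$.

**The phase.** If $Q=0$, take $\gamma=0$ and $\omega=0$. Otherwise put $z(t)=\langle u(t),Q\rangle$, which is a $C^1$ function. Along any sequence $t_j\to\infty$ with $v(t_j)\to e^{i\alpha}Q$, we have

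$$
z(t_j)\to e^{i\alpha}M(Q),\qquad z'(t_j)=i\langle\Delta u(t_j)+F(t_j),Q\rangle\to i\omega e^{i\alpha}M(Q).
$$

So $z(t)\neq0$ for large $t$. Take $\gamma$ to be a continuous argument of $z$ for large $t$. By precompactness, $\gamma'=\operatorname{Im}(z'/z)\to\omega$ and $\|\nabla(v(t)-e^{i\gamma(t)}Q)\|_2\to0$. This proves (II). ∎

**Proof of Theorem 1.1(a).** Take $D=\mathbb R^d$. By Propositions 3.1 and 5.2, each $\mathcal C\in\mathfrak E_D$ is closed, and is $B$-negligible for all sufficiently large balls $B$ centred at the origin.

Every nonempty open subset of $\mathcal X$ contains an element $f$ of such an $\mathcal X_B$. By negligibility, there are arbitrarily small $g$ with $f+g\notin\mathcal C$. So $\mathcal C$ is nowhere dense. Baire's theorem and Proposition 6.1 give the assertion for $\mathcal X$.

For $\mathcal X_B$, use $D=B$. In the subspace $\{f(\cdot,0)=0\}$, the functions of compact spatial support are still dense: replace approximants $f_j$ by $f_j-f_j(\cdot,0)$. Our perturbations vanish near $s=0$, so the same proof applies. ∎

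**Proof of Theorem 1.1(b).** Take $D=B$. List the members of $\mathfrak E_B$ as $\mathcal C_1,\mathcal C_2,\dots$, with each member repeated infinitely often. Fix $k_0\in\mathbb N$ and $\eta_0\in(0,1)$.

Let $g_j$ be independent random functions, where $g_j$ is supplied by the negligibility of $\mathcal C_j$ with parameters $k_0+j$ and $2^{-j}\eta_0$. The series $g=\sum_jg_j$ always converges in Schwartz space. Its sum is supported in $\overline B\times[0,\infty)$ and satisfies $|g|_{k_0}\le\eta_0$.

Let $f\in\mathcal X_B$. Condition on all $g_l$ with $l\ne j$. Since $f+\sum_{l\ne j}g_l\in\mathcal X_B$, we obtain

$$
\mathbb P(f+g\in\mathcal C_j)\le2^{-j}.
$$

Each member of $\mathfrak E_B$ appears infinitely often, so it contains $f+g$ with probability zero. By Proposition 6.1, $f+g$ is almost surely resolving. ∎
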